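\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathcal B}
\newcommand{\Hh}{\mathcal H}
\newcommand{\W}{\mathsf W}
\newcommand{\dd}{\mathbf d}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mb}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Law}{\operatorname{Law}}

\title[Generation of chaos and global mean-field limit]{Generation of molecular chaos and global mean-field limit for swarms with microscopic sensitivity regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

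\begin{abstract}
We prove that transport alone generates molecular chaos in second-order particle systems. If speeds and accelerations are bounded and the entropy is of order $N$, then, on average in time, the configuration can be coupled to a mixture of independent samples so that all but $O(N/\sqrt{\log N})$ positions coincide exactly. No equation for the accelerations is used. Hence every bounded interaction rule that is Lipschitz in the agent's own velocity, and obeys a robust law of large numbers for independent samples, has a global mean-field limit along subsequences. This covers Voronoi neighbours, and opaque agents that hide one another inside sharp vision cones. In the second case the limit is a Vlasov equation with attenuation along lines of sight. For speed-limited agents we show that it has global regular solutions for large data, and we prove propagation of chaos for all times in dimension $d\ge3$.
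\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivation of kinetic equations for swarms in which the sensitivity region of an individual depends on the exact positions of the others. An individual based model prescribes the acceleration of each agent as a response to those it perceives:
\begin{equation}\label{ode}
\dot X_i=V_i,\qquad \dot V_i=A_i(Z),\qquad Z=(X_i,V_i)_{1\le i\le N}.
\end{equation}
In the usual mean-field models, $A_i$ is an average over a fixed fraction of the swarm. Observations suggest other rules. Starlings respond to a bounded number of neighbours \cite{Bal}, often modelled by Voronoi cells \cite{GC}. Also, animals cannot see through each other, so their visual input is a projection in which near bodies hide far ones \cite{Pea,BR}. Our main example is of this second kind. The agents are opaque bodies of radius $\e$, and
\begin{equation}\label{vision}
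A_i(Z)=\int_{\Sigma(V_i)}k\big(\omega,r_{i,\omega},V_i,V_{j(i,\omega)}\big)\,d\omega .
\end{equation}
Here $\Sigma(V_i)$ is a sharp cone of directions, $j(i,\omega)$ is the first agent met when looking in direction $\omega$, and $r_{i,\omega}$ is its depth. The response $k$ combines attraction, repulsion and alignment. Real flocks are reported to be marginally opaque \cite{Pea}, which means that $N\e^{d-1}$ is of order one.

For Lipschitz pair forces, the mean-field limit goes back to \cite{BH,Dob}. Carrillo, Choi, Hauray and Salem \cite{CCHS} treated sharp velocity-dependent regions for transparent point agents, locally in time, by a weak-strong stability estimate; see \cite{CS} for a noisy version. Rough and singular pair forces are treated in \cite{HJ,JW,BDJ,DJ}, and the three-dimensional Coulomb force has recently been reached for short times \cite{HL}. Rank-based weights that involve a positive fraction of the swarm are handled in \cite{BCR}, and smoothed local alignment with a diverging number of neighbours in \cite{WZH}. For a nearest-neighbour jump model, a kinetic equation is obtained in \cite{BD} under the assumption of chaos.

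These arguments do not apply to \eqref{vision}, which is not a sum of pair forces and is not determined by the macroscopic density. For instance, agents travelling in very tight pairs have the same limiting density as independent agents, but form a swarm that is half as opaque. To identify the force one must know the statistics of the positions at the scale $\e$, far below the interparticle distance. One has to prove a microscopic form of molecular chaos, for a deterministic and irreversible dynamics.

Our first result, Theorem \ref{thm:chaos}, says that this property is automatic. It holds for any process with bounded speeds, bounded accelerations and entropy $O(N)$, even if the initial data are correlated. It reduces the mean-field limit, for all times and without regularity of the solution, to a static computation with independent samples (Theorem \ref{thm:mf}). For the rule \eqref{vision}, the limit is
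\begin{equation}\label{kin}
\pa_tf+v\cdot\nabla_xf+\nabla_v\cdot(F[f]f)=0,
\end{equation}
with $\rho_f=\int f\,dv$, an opacity constant $\lambda$, a range of vision $R$, and
\begin{equation}\label{force}
\begin{aligned}
F[f](x,v)&=\int_{\Sigma(v)}S[f](x,\omega,v)\,d\omega,\\
S[f](x,\omega,v)&=\lambda\int_0^R\!\!\int k(\omega,r,v,w)f(x+r\omega,w)\,e^{-\lambda\int_0^r\rho_f(x+s\omega)ds}\,dw\,dr .
\end{aligned}
\end{equation}
To first order in $\lambda$ this is formally a sharp-cone model as in \cite{CCHS}, with a weight of Coulomb type $|x-y|^{1-d}$. For speed-limited agents, we prove that \eqref{kin}--\eqref{force} has global regular solutions for large data (Theorem \ref{thm:wp}), and that chaos propagates for all times (Theorem \ref{thm:poc}). To our knowledge this is the first rigorous kinetic limit for a swarm with occlusion.

Theorem \ref{thm:chaos} is an $N$-body counterpart of velocity averaging \cite{GLPS}. It plays the role that replacement lemmas play in hydrodynamic limits \cite{GPV}, with transport in place of noise. Its closest antecedents are the theorems of Kallenberg \cite{Kal} and Eyink--Spohn \cite{ES}, which identify invariant states of the infinite \emph{free} gas as mixtures of Poisson processes. Poisson statistics for pair forces are obtained in \cite{DJ} by comparison with a regular solution. In the proofs we borrow Austin's device of discarding coordinates \cite[Lemma 3.7]{Aus}, the commutator method of Jabin--Lin--Tadmor \cite{JLT}, and the relative entropy framework of Jabin--Wang \cite{JW}.

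The results have the following limits. We work in a periodic box, with bounded accelerations. Theorem \ref{thm:poc} gives no rate. For Voronoi neighbours, for $\lambda=\infty$, and for sharp cones in the plane, we prove that all limit points are weak solutions, but not that the limit is unique.

Section 2 fixes the assumptions and states the results. Section 3 proves the generation of chaos and the mean-field limit. Section 4 proves global regularity. Section 5 checks the assumptions for the two examples, and Section 6 proves propagation of chaos.

\section{Preliminaries \& Main Results}

\subsection{Distance and entropy: Notation}
Let $d\ge2$, $\T^d=\R^d/\mathbb Z^d$ and $\Omega=\T^d\times\R^d$. A \emph{density} is a probability density on $\Omega$ with bounded velocity support. For $Z=(z_i)=(x_i,v_i)\in\Omega^N$, set $\mu(Z)=\frac1N\sum_i\delta_{z_i}$ and
\[
d_N(Z,Z')=\frac1N\sum_{i=1}^N\mathsf d(z_i,z_i'),\qquad
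\mathsf d(z,z')=\begin{cases}1&\text{if }x\ne x',\\ \min(1,|v-v'|)&\text{if }x=x'.\end{cases}
\]
For laws $P,Q$ on $\Omega^N$, let $\dd(P,Q)$ be the infimum of $\E\,d_N(Z,Z')$ over all couplings. This is a version of Ornstein's distance. It is jointly convex, and it is small only if most positions can be matched \emph{exactly}.

Fix a smooth even probability density $\phi$ supported in the unit ball. Put $\phi_r=r^{-d}\phi(\cdot/r)$, periodized when it acts on $x$. Let $\Psi_{r,\eta}$ be the operation on laws that adds to each particle an independent noise with density $\phi_r(x)\phi_\eta(v)$. Coupling each coordinate maximally gives
\begin{gather}
\dd(g^{\otimes N},\tilde g^{\otimes N})\le\|g-\tilde g\|_{L^1},\label{tens}\\
\dd(\Psi_{r,\eta}\Law Z,\Psi_{r,\eta}\Law Z')\le\frac CN\sum_i\E\Big[\frac{|x_i-x_i'|}r+\frac{|v_i-v_i'|}\eta\Big].\label{jit}
\end{gather}
We abbreviate $\psi_\eta(x,v)=\phi_{\eta^{12}}(x)\phi_\eta(v)$.

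We write $\Hh(P)=\int P\log P$, and $\Hh(P|Q)$ for the relative entropy. The following fact is classical \cite{RR,HM}. If $Z^N$ is exchangeable with law $P^N$, and $\mu(Z^N)$ converges in law to a random measure $g$, then for every density $f$
\begin{equation}\label{lsc}
\E\,\Hh(g|f)\le\liminf_{N\to\infty}N^{-1}\Hh(P^N|f^{\otimes N}).
\end{equation}

\subsection{Interaction rules: Assumptions}
The rule $A=(A_1,\dots,A_N)$ may depend on $N$. We assume the following, with a constant $a$ independent of $N$.
\begin{itemize}
\item[{\bf (H1)}] $A$ is Borel and commutes with relabelling. Moreover $|A_i|\le a$, and $A_i$ is $a$-Lipschitz in $v_i$.
\item[{\bf (H2)}] For each density $g$ there is a bounded field $F[g]$, defined $g$-a.e., with the following property. If the random configurations $Z^N$ have a.s.\ distinct positions and $\dd(\Law Z^N,g^{\otimes N})\to0$, then
\[
\frac1N\sum_i\varphi(z_i)\cdot A_i(Z^N)\to\int\varphi\cdot F[g]\,g\quad\text{in probability}
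\]
for every bounded Lipschitz vector field $\varphi$.
\end{itemize}
Assumption {\bf(H2)} involves no dynamics. It is a law of large numbers for independent samples that survives the corruption of $o(N)$ agents. No pair structure and no continuity in the positions are required.

\subsection{Particle system: Liouville solutions}
We consider exchangeable initial laws $P_0^N$ such that
\begin{equation}\label{init}
|V_i(0)|\le a\ \text{ a.s.},\qquad \Hh(P_0^N)\le aN.
\end{equation}

\begin{definition}
A \emph{Liouville solution} is an exchangeable random curve $Z(t)$ that a.s.\ solves \eqref{ode} in integral form, whose laws $P_t^N$ are absolutely continuous, and for which
\begin{equation}\label{liou}
\Hh(P_t^N)\le\Hh(P_0^N)-\int_0^t\E\sum_i\dv_{v_i}A_i(Z(s))\,ds,\qquad t\ge0.
\end{equation}
\end{definition}

For smooth $A$, the classical flow is such a solution, with equality in \eqref{liou}. Under {\bf(H1)} and \eqref{init}, the speeds and $\Hh(P^N_t)/N$ are at most $C(1+t)$. Our results apply to every Liouville solution, and we write $\mu_t^N=\mu(Z(t))$.

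\begin{proposition}
Under {\bf(H1)} and \eqref{init}, a global Liouville solution exists.
\end{proposition}
\begin{proof}
Let $A^\kappa$ be a symmetric mollification of $A$, and $Z^\kappa$ the corresponding classical solution. The laws of $Z^\kappa$ are tight, so a subsequence converges to an exchangeable curve $Z$. By the entropy bound, the marginals at each time converge weakly in $L^1$. Since $A^\kappa$ and its divergence converge boundedly a.e., \eqref{liou} follows by lower semicontinuity. For the same reason, every bounded continuous field $B$ satisfies
\[
\E\Big|V(t)-V(0)-\int_0^tB(Z)\,ds\Big|\le\int_0^t\E|A-B|(Z(s))\,ds .
\]
Letting $B\to A$ in $L^1(P^N_s\,ds)$ gives \eqref{ode}.
\end{proof}

\subsection{Visual sensitivity regions}\label{sec:vis}
Let $\Sp$ be the unit sphere, $d\omega$ its normalized measure, and $\B$ the open unit ball of $\R^d$. Fix $R=1/4$ and radii $\e=\e_N\le1/10$ with
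\[
\e_N\to0,\qquad N\,|B^{d-1}|\,\e_N^{d-1}\to\lambda\in(0,\infty],
\]
where $|B^{d-1}|$ is the volume of the unit ball of $\R^{d-1}$. Agent $j$ lies on the line of sight $(i,\omega)$, at depth $r$, if
\[
x_j-x_i=r\omega+p,\qquad 0<r\le R,\quad p\perp\omega,\quad |p|\le\e .
\]
The agent $j(i,\omega)$ is the one of least depth $r_{i,\omega}$. For disjoint balls of radius $\e$, this is the order in which the line meets them. Let
\[
S_i(\omega,v)=k(\omega,r_{i,\omega},v,v_{j(i,\omega)}),
\]
with $S_i=0$ if there is no such agent or if there is a tie. The function $k$ is smooth, and is bounded together with its derivatives. Then \eqref{vision} reads $A_i=\int_{\Sigma(v_i)}S_i(\omega,v_i)\,d\omega$.

As in \cite[Section 5.3]{CCHS}, we use the cones $\Sigma(v)=\{\omega:\omega\cdot v\ge|v|\cos\theta(|v|)\}$. Here $\theta$ is smooth with values in $(0,\pi]$, equal to $\pi$ near $0$, and constant near infinity. We have $|\Sigma(v)\Delta\Sigma(w)|\le C|v-w|$. Differentiating in polar coordinates about $v$ gives
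\[
\nabla_v\int_{\Sigma(v)}u\,d\omega=\int u\,d\nu_v,
\]
where $\nu_v$ is a vector measure on the edge of the cone, with the following properties.
\begin{itemize}
\item[(a)] Its mass is bounded. By rotation invariance, $\int_\B|\nu_v|\,dv\le C\,d\omega$. In particular the formula holds for a.e.\ $v$ when $u$ is only bounded and Borel.
\item[(b)] The map $v\mapsto\int u\,d\nu_v$ is Lipschitz, with constant $C\|u\|_{W^{1,\infty}(\Sp)}$.
\item[(c)] It has no atoms if $d\ge3$, and it vanishes if $\theta\equiv\pi$.
\end{itemize}

Let $\lambda<\infty$. Since $\lambda\int_0^R\rho\,e^{-\lambda\int_0^r\rho}dr\le1$ on every line, all densities $g,\tilde g$ satisfy
\begin{equation}\label{Sbd}
\begin{gathered}
\|S[g](x,\omega,\cdot)\|_{C^2}\le C,\qquad \|(S[g]-S[\tilde g])(x,\omega,\cdot)\|_{C^2}\le C\min(1,D),\\
\text{where}\quad D(x,\omega)=\int_0^R\!\!\int|g-\tilde g|(x+r\omega,w)\,dw\,dr .
\end{gathered}
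\end{equation}
Indeed, the ratio of the two exponentials in \eqref{force} lies in $[e^{-\lambda D},e^{\lambda D}]$.

\subsection{Limiting kinetic equation: Well-posedness}
We say that the agents are \emph{speed-limited} if
\begin{equation}\label{tang}
k(\omega,r,v,w)\cdot v=0\quad\text{when }|v|=1.
\end{equation}
Then $\T^d\times\B$ is invariant for the particles and for the characteristics. An example is $k=(I-v\otimes v)\big(\alpha_1(r)(w-v)+\alpha_2(r)\omega\big)$ for $|v|,|w|\le2$.

\begin{theorem}\label{thm:wp}
Let $d\ge2$ and $0<\lambda<\infty$, and assume \eqref{tang}. Let $f_0$ be a density on $\T^d\times\B$ with $\log f_0\in W^{1,\infty}$. Then \eqref{kin}--\eqref{force} has a unique global solution with initial datum $f_0$ such that $\log f\in W^{1,\infty}((0,T)\times\T^d\times\B)$ for every $T$.
\end{theorem}

\subsection{Particles to continuum: Mean-field limit}
The central statement makes no reference to an interaction rule.

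\begin{theorem}[Generation of chaos]\label{thm:chaos}
Let $Z(t)$, $0\le t\le T$, be an exchangeable process in $\Omega^N$ with laws $P_t^N$ and empirical measures $\mu^N_t$. Assume that
\[
\dot X_i=V_i,\qquad |V_i|\le a,\qquad \E|V_i(t)-V_i(s)|\le a|t-s|,\qquad \Hh(P_t^N)\le aN .
\]
Then, for $N^{-1/(48d)}\le\eta\le1/2$,
\[
\int_0^T\dd\Big(P_t^N,\ \E\big[(\mu_t^N*\psi_\eta)^{\otimes N}\big]\Big)\,dt\le\frac{C(d,a,T)}{\sqrt{|\log\eta|}} .
\]
\end{theorem}

\begin{remark}
The rate cannot be better than $1/\log N$. Consider free transport of independent particles, of which $N/\log N$ are given a companion at phase-space distance of order $N^{-2}$. The entropy is $O(N)$, and the pairs stay within distance $CN^{-2}$. A sample from $\mu^N_t*\psi_\eta$ has, with high probability, no such pair.
\end{remark}

\begin{theorem}[Global mean-field limit]\label{thm:mf}
Assume {\bf(H1)}, {\bf(H2)} and \eqref{init}, and let $T>0$ be arbitrary. For any Liouville solutions, the laws of $\mu^N$ are tight in $C([0,T];\mathcal P(\Omega))$. If a subsequence converges in law to a possibly random curve $f$, then $f_t$ is a.s.\ a density for each $t$, and:
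\begin{itemize}
\item[(i)] $\int_0^T\dd(P_t^N,\E[f_t^{\otimes N}])\,dt\to0$ along this subsequence;
\item[(ii)] almost surely, $f$ solves \eqref{kin} in the sense of distributions.
\end{itemize}
\end{theorem}

Section 5 shows that this applies to the visual rule for every $\lambda\in(0,\infty]$, and to Voronoi neighbours. In the marginally opaque regime the whole sequence converges.

\begin{theorem}[Propagation of chaos for all times]\label{thm:poc}
In the setting of Theorem \ref{thm:wp}, suppose that $d\ge3$, or that $d=2$ and $\theta\equiv\pi$. Let $P_0^N$ be exchangeable with $\Hh(P_0^N|f_0^{\otimes N})=o(N)$. Then all Liouville solutions of \eqref{ode}--\eqref{vision} satisfy
\[
\Hh(P_t^N|f_t^{\otimes N})=o(N)\qquad\text{for every }t\ge0 .
\]
In particular, the law of any fixed number $m$ of agents converges to $f_t^{\otimes m}$ in $L^1$.
\end{theorem}

\begin{remark}
For point agents, $A_i$ jumps when a neighbour crosses the edge of the cone. The velocity-dependent rules of \cite{CCHS} therefore do not satisfy {\bf(H1)}. In \eqref{vision}, at most one body is seen in each direction, so $A_i$ is Lipschitz in $v_i$ uniformly in $N$, although the cone is sharp. This is the source of our global bounds.
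\end{remark}

\section{Mean-field limit: Proof}

\subsection{Two lemmas}
Let $\gamma$ be the uniform probability on $\T^d\times\{|v|\le a\}$. The first lemma is the classical averaging estimate, combined with a truncation.

\begin{lemma}\label{lem:one}
Let $g$ be a density with $\Hh(g|\gamma)<\infty$, and set $u(s,x,v)=\int g(x-sw,w)\phi_\eta(v-w)\,dw$. For $r,\eta,\tau\in(0,1]$ and $K>1$,
\[
\frac1\tau\int_0^\tau\|u(s)-u(s)*_x\phi_r\|_{L^1}\,ds\le C\,\frac{1+\Hh(g|\gamma)}{\log K}+CK\sqrt{\frac r{\tau\eta}} .
\]
\end{lemma}
\begin{proof}
The mass of $g\mb_{\{g>K\}}$ is bounded by the first term, so we may replace $g$ by $g\mb_{\{g\le K\}}$. Fix $v$ and put $G(x,w)=g(x,w)\phi_\eta(v-w)$. Then $\|G\|_{L^2}^2\le CK^2\eta^{-d}$, and the Fourier coefficients in $x$ satisfy $\hat u(s,p)=\int\hat G(p,w)e^{-2\pi is\,p\cdot w}dw$. For $p\ne0$, use Plancherel's theorem in $s$, then Cauchy--Schwarz on the hyperplanes orthogonal to $p$:
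\[
\int_\R|\hat u(s,p)|^2ds\le\frac{C\eta^{d-1}}{|p|}\int|\hat G(p,w)|^2dw .
\]
Since $|1-\hat\phi(rp)|^2\le Cr|p|$, summing over $p$ gives $\int\|u-u*_x\phi_r\|_{L^2_x}^2ds\le CK^2r/\eta$. Apply Cauchy--Schwarz in $(s,x)$ and integrate over $|v|\le a+1$.
\end{proof}

The law of one particle given all the others may be very singular, even when the total entropy is $O(N)$. Discarding a few particles cures this, as in \cite[Lemma 3.7]{Aus}.

\begin{lemma}\label{lem:disc}
Let $Z$ be exchangeable with law $P$. Let $0<\delta<1$ and $n=N-\lfloor\delta N\rfloor$. For $i\le n$, the conditional law $g_i$ of $z_i$ given $(z_j)_{j\le n,\,j\ne i}$ satisfies $\E\,\Hh(g_i|\gamma)\le\Hh(P|\gamma^{\otimes N})/(\delta N)$.
\end{lemma}
\begin{proof}
Put $\Delta_m=\E\,\Hh(\Law(z_1|z_2,\dots,z_m)\,|\,\gamma)$. By convexity, $\Delta_m$ is nonnegative and nondecreasing in $m$. By the chain rule and exchangeability, $\sum_{m\le N}\Delta_m=\Hh(P|\gamma^{\otimes N})$. Hence $(N-n+1)\Delta_n\le\Hh(P|\gamma^{\otimes N})$.
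\end{proof}

\subsection{Proof of Theorem \ref{thm:chaos}}
Set $\delta=\frac12|\log\eta|^{-1/2}$ and take $n$ as in Lemma \ref{lem:disc}. Let $Q_t$ be the law of the first $n$ particles at time $t$. Define
\[
r_0=\eta^{12},\qquad r_{j+1}=r_j^{3/2},\qquad\Psi_j=\Psi_{r_j,\eta},
\]
so that $\eta\ge r_j^{1/12}$ for all $j$.

\medskip\noindent{\bf Step 1. One scale.} We claim that
\begin{equation}\label{scale}
\int_0^T\dd(\Psi_jQ_t,\Psi_{j+1}Q_t)\,dt\le\frac{C}{\delta|\log r_j|}.
\end{equation}
Cut $[0,T]$ into intervals of equal length $\tau$, with $c\,r_j^{5/6}\le\tau\le r_j^{5/6}$. On one such interval $[t_0,t_0+\tau]$, let $G_t$ be the law of the freely transported configuration
\[
\big(X_i(t_0)+(t-t_0)V_i(t_0),\ V_i(t_0)\big)_{i\le n}.
\]
In mean, its positions and velocities differ from the true ones by at most $a\tau^2$ and $a\tau$. By \eqref{jit}, for $m\in\{j,j+1\}$,
\[
\dd(\Psi_mQ_t,\Psi_mG_t)\le C\Big(\frac{\tau^2}{r_{j+1}}+\frac\tau\eta\Big)\le Cr_j^{1/6}.
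\]

Now pass from $\Psi_jG_t$ to $\Psi_{j+1}G_t$ in $n$ steps, changing the noise scale of one particle at each step. At step $i$, condition on the states at time $t_0$ and on the noises of the other $n-1$ particles. Their final states are then fixed, and they are the same before and after the step. The $i$-th particle has conditional density $u_i(t-t_0)*_x\phi_{r_j}$ before the step and $u_i(t-t_0)*_x\phi_{r_{j+1}}$ after it. Here $u_i$ is built as in Lemma \ref{lem:one} from the density $g_i$ given by Lemma \ref{lem:disc} at time $t_0$. Coupling these two densities maximally, we obtain
\[
\dd(\Psi_jG_t,\Psi_{j+1}G_t)\le\frac1n\sum_{i\le n}\E\big\|u_i(t-t_0)*_x(\phi_{r_j}-\phi_{r_{j+1}})\big\|_{L^1}.
\]
We have $\E\,\Hh(g_i|\gamma)\le C/\delta$ and $r_j/(\tau\eta)\le Cr_j^{1/12}$. Apply Lemma \ref{lem:one} at both scales, with $K=r_j^{-1/48}$. The time average of the right-hand side is then at most $C/(\delta|\log r_j|)+Cr_j^{1/48}$. Summing over the intervals proves \eqref{scale}.

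\medskip\noindent{\bf Step 2. All scales.} The bounds \eqref{scale} form a geometric series. Since $Q_t$ is absolutely continuous, $\Psi_jQ_t$ converges in $L^1$, as $j\to\infty$, to the law in which only the velocities are perturbed. That law is within distance $\eta$ of $Q_t$. Restoring the discarded particles costs at most $\delta$. Therefore
\begin{equation}\label{allscales}
\int_0^T\dd(P_t^N,\Psi_0P_t^N)\,dt\le C\Big(\frac1{\delta|\log\eta|}+\eta+\delta\Big)\le\frac C{\sqrt{|\log\eta|}}.
\end{equation}

\medskip\noindent{\bf Step 3. Resampling.} Given $Z=Z(t)$, draw an independent sample $Z^*$ of size $N$ from $\mu(Z)$. Partition the support of $\gamma$ into $Cr^{-2d}$ cells of diameter at most $r$. By Cauchy--Schwarz, the cell counts of $Z$ and $Z^*$ differ in total by at most $Cr^{-d}\sqrt N$ in expectation. With $r=N^{-1/(2d+2)}$, we thus find a random permutation $\sigma$ such that
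\[
\E\,\frac1N\sum_i|z_i-z^*_{\sigma(i)}|\le CN^{-1/(2d+2)}\le CN^{-1/(3d)} .
\]
Let $\pi$ be an independent uniform permutation. Then $(z_{\pi(i)})$ has law $P_t^N$. Also $(z^*_{\sigma(\pi(i))})$ has law $\E[(\mu_t^N)^{\otimes N}]$, because $\sigma\circ\pi$ is uniform and independent of $Z^*$. By \eqref{jit},
\[
\dd\big(\Psi_0P_t^N,\E[(\mu_t^N*\psi_\eta)^{\otimes N}]\big)\le C\eta^{-12}N^{-1/(3d)}\le C\eta^4 .
\]
Together with \eqref{allscales}, this proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:mf}}
The curves $\mu^N$ are uniformly Lipschitz for the Wasserstein distance, and are supported in a fixed compact set. This gives tightness. By \eqref{lsc}, $f_t$ is a.s.\ a density. Theorem \ref{thm:chaos} applies with a larger constant $a$.

For fixed $\eta$, the map $\mu\mapsto\mu*\psi_\eta$ is continuous from the weak topology to $L^1$. By Skorokhod's representation, convexity and \eqref{tens},
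\[
\limsup_N\int_0^T\dd(P_t^N,\E[f_t^{\otimes N}])\,dt\le\frac C{\sqrt{|\log\eta|}}+\int_0^T\E\|f_t*\psi_\eta-f_t\|_{L^1}dt .
\]
Letting $\eta\to0$ proves (i). Passing to a further subsequence, we may assume that the integrand in (i) tends to zero for a.e.\ $t$.

For (ii), fix $\varphi\in C_c^\infty([0,T)\times\Omega)$ and define the bounded functionals
\[
\Phi_t^N(Z)=\frac1N\sum_i\nabla_v\varphi(t,z_i)\cdot A_i(Z),\qquad\Phi_t(g)=\int\nabla_v\varphi(t)\cdot F[g]\,g .
\]

$\diamond$ \emph{Continuity of $\Phi_t$.} Let $g_j\to g$ in $L^1$. Using {\bf(H2)} for $g_j$, choose $N_j\uparrow\infty$ such that $\int\Phi_t^{N_j}\,dg_j^{\otimes N_j}-\Phi_t(g_j)\to0$. By \eqref{tens} and {\bf(H2)} for $g$, these integrals tend to $\Phi_t(g)$. Hence $\Phi_t(g_j)\to\Phi_t(g)$.

$\diamond$ \emph{Replacement of the force.} For a.e.\ $t$, we claim that
\begin{equation}\label{repl}
\E\big|\Phi_t^N(Z(t))-\Phi_t(\mu_t^N*\psi_\eta)\big|\to\E\big|\Phi_t(f_t)-\Phi_t(f_t*\psi_\eta)\big| .
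\end{equation}
By gluing, there are triples $(Z,Z',g)$ in which $Z$ has law $P_t^N$, $g$ has the law of $f_t$, $Z'$ has conditional law $g^{\otimes N}$, and $\E\,d_N(Z,Z')\to0$. Every subsequence has a further one along which $\E[d_N(Z,Z')\,|\,g]\to0$ for a.e.\ $g$. Conditionally on such a $g$, assumption {\bf(H2)} gives $\Phi_t^N(Z)\to\Phi_t(g)$ in probability. Also $\mu(Z)*\psi_\eta\to g*\psi_\eta$ in $L^1$, in probability. Dominated convergence proves \eqref{repl}.

$\diamond$ \emph{Passage to the limit.} The functional
\[
W_\eta(\mu)=\langle\mu_0,\varphi(0)\rangle+\int_0^T\Big(\langle\mu_t,\pa_t\varphi+v\cdot\nabla_x\varphi\rangle+\Phi_t(\mu_t*\psi_\eta)\Big)dt
\]
is bounded and continuous. By \eqref{ode}, $W_\eta(\mu^N)=\int_0^T\big(\Phi_t(\mu^N_t*\psi_\eta)-\Phi^N_t(Z(t))\big)dt$. Hence \eqref{repl} gives
\[
\E|W_\eta(f)|\le\int_0^T\E|\Phi_t(f_t)-\Phi_t(f_t*\psi_\eta)|\,dt .
\]
As $\eta\to0$, the right-hand side vanishes and $W_\eta(f)$ tends to the weak formulation of \eqref{kin}. A countable dense family of test functions completes the proof.\qed

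\section{Global-in-time existence and uniqueness of regular solutions}

\subsection{Local solutions}
For $u=\log f$ and $F=F[f]$, the equation is
\begin{equation}\label{logeq}
\pa_tu+v\cdot\nabla_xu+F\cdot\nabla_vu=-\dv_vF\qquad\text{in }\T^d\times\B .
\end{equation}
By \eqref{tang}, no boundary condition is needed. From \eqref{Sbd}, (a) and (b) we get
\begin{equation}\label{Fbd}
\begin{gathered}
|F|+|\nabla_vF|\le C,\qquad|\nabla_xF|+|\nabla_{x,v}\dv_vF|\le C(1+\|\nabla_xf\|_\infty),\\
|F[f]-F[g]|+|\dv_v(F[f]-F[g])|\le C\|f-g\|_\infty .
\end{gathered}
\end{equation}
Solve \eqref{logeq} iteratively along characteristics, with $F$ computed from the previous iterate. Each iterate is a density and satisfies $|u|\le\|\log f_0\|_\infty+Ct$. By \eqref{Fbd}, the iterates are bounded in $W^{1,\infty}$ and contract in $L^\infty$, on a time interval depending only on $\|\log f_0\|_{W^{1,\infty}}$. The same difference estimate gives uniqueness. The solution continues as long as $\|\nabla_{x,v}u\|_\infty$ stays bounded.

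From now on we work within a bounded time interval, on which $|u|\le C$. For $t_1$ in the lifespan of the solution, put
\[
L=L(t_1)=e+\sup_{t\le t_1}\|\nabla_{x,v}u(t)\|_\infty,\qquad\ell=\log L .
\]
No constant will depend on $t_1$ or $L$. The bound \eqref{Fbd} on $\nabla_xF$ is linear in $L$, and we must improve it to a logarithmic bound along characteristics.

\subsection{A pointwise bound for the force}
Extend $f$ periodically in $x$ and by zero for $|v|\ge1$. By \eqref{tang} it still solves \eqref{kin}. View $f(t,x)$ as an element of the Hilbert space $\W=H^{-3/2}(\R^d_v)$, and define the scale-invariant seminorms
\[
\beta_s(t,x)^2=s^{1-d}\iint_{B(x,s)^2}\frac{\|f(t,y)-f(t,y')\|_\W^2}{|y-y'|^{d+1}}\,dy\,dy' .
\]
Sums over $s$ run over $s=2^{-n}$, $n\ge1$.

\begin{lemma}\label{lem:pt}
For $t\le t_1$ and all $x,v$,
\[
|\nabla_xF(t,x,v)|\le\Gamma(t,x):=C+C\Big(\sqrt\ell+\sum_ss\beta_s\Big)\sum_{s\ge1/L}\beta_s .
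\]
\end{lemma}
\begin{proof}
Let $\tilde f(r,\omega)=f(t,x+r\omega)$, and let $b(r)$ be the seminorm of $\tilde f(r,\cdot)$ in $H^{1/2}(\Sp;\W)$. Polar coordinates on an annulus $I\times\Sp$, and the inclusion $H^{1/2}(I\times\Sp)\subset L^2(I;H^{1/2}(\Sp))$ modulo constants, give after scaling
\begin{equation}\label{slice}
\int_{s/4}^{s/2}b(r)^2\,\frac{dr}r\le C\beta_s^2 .
\end{equation}
Differentiating \eqref{force} in a unit direction $\mathbf e$, we find
\[
\pa_{\mathbf e}F=\int_{\Sigma(v)}\int_0^R\Big\langle p(r,\omega),\ (\mathbf e\cdot\omega)\,\pa_r\tilde f+\frac1r\,\mathbf e\cdot\nabla_\omega\tilde f\Big\rangle\,dr\,d\omega .
\]
Here $p(r,\omega)$ is the following function of $w$, multiplied by a fixed cutoff equal to $1$ on $\B$:
\[
\lambda k(\omega,r,v,w)\,e^{-\lambda\int_0^r\rho_f}-\lambda^2\int_r^R\big\langle k(\omega,r',v,\cdot),\tilde f(r',\omega)\big\rangle\,e^{-\lambda\int_0^{r'}\rho_f}dr' ,
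\]
with $\rho_f$ integrated along the line of sight. As a function with values in $\W'=H^{3/2}$, $p$ is bounded and uniformly Lipschitz in $r$. Moreover
\[
\|p(r,\omega)-p(r,\omega')\|_{\W'}\le C|\omega-\omega'|+C\int_0^R\|\tilde f(r',\omega)-\tilde f(r',\omega')\|_\W\,dr' .
\]
By Minkowski's inequality and \eqref{slice}, $\|p(r,\cdot)\|_{H^{1/2}(\Sp;\W')}\le C(1+\sum_ss\beta_s)$.

The radial term is $O(1)$, after an integration by parts in $r$. In the angular term the integrand is $O(L)$. At a cost $O(1)$ we may therefore drop the range $r<1/L$, and replace $\mb_{\Sigma(v)}$ by its mollification $\chi_L$ at angular scale $1/L$. A rotation by an angle $h$ changes $\chi_L$ by at most $C\min(h,Lh^2)$ in squared $L^2$ norm. Hence $\|\chi_L\|^2_{H^{1/2}}\le C\ell$. As $\chi_L$ and $p$ are bounded, duality between $H^{1/2}(\Sp)$ and $H^{-1/2}(\Sp)$ yields
\[
\Big|\int_\Sp\langle\chi_Lp,\ \mathbf e\cdot\nabla_\omega\tilde f\rangle\,d\omega\Big|\le C\Big(\sqrt\ell+\sum_ss\beta_s\Big)b(r).
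\]
Integrate against $dr/r$ over $r\geq1/L$ and use \eqref{slice}.
\end{proof}

\subsection{Gain of half a derivative}
We use the Kato--Ponce inequality \cite{KP,Li} in the following form. Let $J=(1-\Delta)^{1/2}$ on $\R^n$, and let $1<p,q,r<\infty$ with $1/r=1/p+1/q$. Then $\|[J,b]g\|_r\le C\|b\|_{W^{1,q}}\|g\|_p$. For the operator $U=\pa_\alpha J^{-1}$ we have
\[
[U,b]\pa_j=-U[J,b]J^{-1}\pa_j+(\pa_\alpha b)J^{-1}\pa_j ,
\]
and therefore
\begin{equation}\label{KP}
\|[U,b]\pa_jg\|_r\le C\|b\|_{W^{1,q}}\|g\|_p .
\end{equation}
Fix $q=2d/(2d-1)$. The next lemma modifies the multiplier of \cite{JLT} so that it almost commutes with the force.

\begin{lemma}\label{lem:avg}
Let $\pa_tg+v\cdot\nabla_xg+G\cdot\nabla_vg=h$ on a time interval $I$ with $|I|\le1$. Suppose that $g,G,h$ are supported in $\{|x|\le3,\ |v|\le2\}$, that $G$ is Lipschitz in $(x,v)$, and that $|g|+|h|+|G|+|\nabla_vG|\le C_0$. Then, for every $\Lambda\ge1$,
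\[
\int_I\|g\|^2_{\dot H^{1/2}(\R^d_x;\W)}dt\le C\Lambda+\frac C\Lambda\int_I\|\nabla_xG\|_{L^q}\,dt,\qquad C=C(d,C_0).
\]
\end{lemma}
\begin{proof}
By Friedrichs' commutator lemma, we may argue as if $g$ were smooth. Let $(\xi,\zeta)$ be the Fourier variables of $(x,v)$, and put
\[
\langle\zeta\rangle=(1+|\zeta|^2)^{1/2},\qquad m_0=(|\xi|^2+\Lambda^2\langle\zeta\rangle^2)^{1/2},\qquad m=\frac{\xi\cdot\zeta}{m_0\langle\zeta\rangle}.
\]
Then $|m|\le1$ and
\[
\xi\cdot\nabla_\zeta m=\frac1{m_0}\Big(\frac{|\xi|^2}{\langle\zeta\rangle}-\frac{(\xi\cdot\zeta)^2}{\langle\zeta\rangle^3}\Big)-\frac{\Lambda^2(\xi\cdot\zeta)^2}{m_0^3\langle\zeta\rangle}\ge\frac{|\xi|^2}{m_0\langle\zeta\rangle^3}-\Lambda .
\]
Separating the cases $|\xi|\ge\Lambda\langle\zeta\rangle$ and $|\xi|<\Lambda\langle\zeta\rangle$, we get $|\xi|\langle\zeta\rangle^{-3}\le\sqrt2\,\xi\cdot\nabla_\zeta m+3\Lambda$.

Let $M$ be the Fourier multiplier with symbol $m$. With the unitary Fourier transform,
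\[
\frac d{dt}\langle g,Mg\rangle=-\int\xi\cdot\nabla_\zeta m\,|\hat g|^2+\langle2h+g\dv_vG,Mg\rangle-\langle g,[M,G\cdot\nabla_v]g\rangle .
\]
It remains to bound the last term by $C+C\Lambda^{-1}\|\nabla_xG\|_q$. Write $M=-\sum_\alpha P_\alpha Q_\alpha$, where $P_\alpha$ and $Q_\alpha$ have symbols $i\xi_\alpha/m_0$ and $i\zeta_\alpha/\langle\zeta\rangle$. Then
\[
[P_\alpha Q_\alpha,G\cdot\nabla_v]=P_\alpha[Q_\alpha,G]\cdot\nabla_v+[P_\alpha,G]\cdot\nabla_vQ_\alpha .
\]
For the first term, apply \eqref{KP} in $v$ for each fixed $x$, with exponents $4$, $4$ and $r=2$. Its contribution is $O(1)$. In the variables $(\Lambda x,v)$, the operator $P_\alpha$ has the form $U$. So \eqref{KP} with $p=4d$, for which $1/q+2/p=1$, bounds the second contribution by
\[
C\big(\|G\|_q+\|\nabla_vG\|_q+\Lambda^{-1}\|\nabla_xG\|_q\big)\|g\|_{4d}\|Q_\alpha g\|_{4d}.
\]
The Jacobian factors of the dilation cancel, and $Q_\alpha$ is bounded on $L^{4d}$. Integrating in time concludes the proof.
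\end{proof}

Define
\[
\mathcal E=1+\sup\frac1s\int_I\beta_s(t,x)^2dt ,
\]
where the supremum is over all dyadic $s\le1/2$, all $x$, and all intervals $I\subset[0,t_1]$ with $|I|\le s$. This number is finite, since $\beta_s\le CLs$. Pairs of points of $B(x,4s)$ at distance more than $s/2$ contribute $O(1)$ to $\beta_{4s}^2$. The other pairs are covered by boundedly many balls of radius $s$. Hence
\begin{equation}\label{cover}
\int_I\beta_{4s}(t,x)^2dt\le Cs\,\mathcal E\qquad\text{for }|I|\le s .
\end{equation}

\begin{lemma}\label{lem:E}
We have $\mathcal E\le C\sqrt\ell$.
\end{lemma}
\begin{proof}
Fix a dyadic scale $\sigma$, a point $x_0$, and an interval $I$ starting at $t_0$ with $|I|\le\sigma$. Let $\chi$ equal $1$ on $B(0,1)$ and vanish outside $B(0,2)$. Apply Lemma \ref{lem:avg} to $g=\chi(x)f(t_0+\sigma t,x_0+\sigma x,v)$. The field $G$ is $\sigma F(t_0+\sigma t,x_0+\sigma x,v)$, cut off outside the support of $g$, and the source is bounded by \eqref{Fbd}. Writing $\|\cdot\|_{q,\sigma}$ for the $L^q$ norm with respect to normalized measure on $B(x_0,3\sigma)$, we obtain
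\begin{equation}\label{self}
\frac1\sigma\int_I\beta_\sigma(t,x_0)^2dt\le C\Lambda+\frac{C\sigma}\Lambda\int_I\|\Gamma(t)\|_{q,\sigma}\,dt .
\end{equation}
Lemma \ref{lem:pt} gives $\Gamma\le C\ell+C(\sum_s\beta_s)^2$. We split the sum at $s=\sigma$.

For $s\ge\sigma$ we have $\beta_s(x)\le C\beta_{4s}(x_0)$ on $B(x_0,3\sigma)$. For $s<\sigma$ we have $\beta_s^2\le s^{1-d}\,\mb_{B(0,s)}*\kappa$ on that ball, where
\[
\kappa(y)=\mb_{B(x_0,4\sigma)}(y)\int_{B(x_0,4\sigma)}\frac{\|f(y)-f(y')\|_\W^2}{|y-y'|^{d+1}}dy',\qquad\|\kappa\|_1=(4\sigma)^{d-1}\beta_{4\sigma}(x_0)^2 .
\]
Since $1-d+d/q=1/2$, Young's inequality gives $\|\beta_s^2\|_{q,\sigma}\le C(s/\sigma)^{1/2}\beta_{4\sigma}(x_0)^2$. Therefore
\[
\Big\|\sum_s\beta_s\Big\|_{2q,\sigma}\le C\sum_{s\ge\sigma}\beta_{4s}(x_0).
\]
By \eqref{cover}, the right-hand side has $L^2(I)$ norm at most $C\sum_s\sqrt{s\mathcal E}\le C\sqrt{\mathcal E}$. Inserting this into \eqref{self} and taking the supremum gives $\mathcal E\le C\Lambda+C\Lambda^{-1}(\ell+\mathcal E)$. Choose $\Lambda=2C\sqrt\ell$.
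\end{proof}

\subsection{Proof of Theorem \ref{thm:wp}}
Let $X(t)$ be the position along a characteristic, so that $|\dot X|\le1$. Let $I\subset[0,t_1]$ be an interval of length $\tau$. Cutting $I$ into pieces of length at most $s$ and using \eqref{cover}, we get
\[
\|\beta_s(\cdot,X(\cdot))\|_{L^2(I)}\le C\sqrt{(\tau+s)\mathcal E}.
\]
There are $O(\ell)$ dyadic scales above $1/L$. By Cauchy--Schwarz and Lemma \ref{lem:E},
\begin{equation}\label{along}
\int_I\Gamma(t,X(t))\,dt\le C\tau+C\big(\sqrt{\ell\tau}+\sqrt{\mathcal E}\big)\sqrt{\mathcal E}\,\big(1+\ell\sqrt\tau\big)\le C(\ell+\ell^2\tau).
\end{equation}

Put $y=|\nabla_xu|+\ell|\nabla_vu|$ and $Y(t)=1+\|y(t)\|_\infty$. Differentiate \eqref{logeq} and use \eqref{Fbd} and Lemma \ref{lem:pt}. Along almost every characteristic,
\[
\dot y\le\ell^{-1}\Gamma\,y+C\ell\,Y .
\]
By \eqref{along}, for $t_0\le t\le t_1$,
\[
Y(t)\le Ce^{C\ell(t-t_0)}Y(t_0)+C\ell\int_{t_0}^te^{C\ell(t-s)}Y(s)\,ds .
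\]
Gronwall's lemma gives $Y(t)\le Ce^{C_1\ell(t-t_0)}Y(t_0)$, and hence
\[
L(t_1)\le CL(t_0)\,L(t_1)^{C_1(t_1-t_0)}\log L(t_1).
\]
If $t_1-t_0\le1/(2C_1)$, this bounds $L(t_1)$ in terms of $L(t_0)$. Since $C_1$ is fixed on bounded time intervals, $L$ cannot blow up in finite time.\qed

\section{Examples of Sensitivity Regions}

\subsection{Opaque agents with vision cones}
We use the setting of Section \ref{sec:vis}, without assuming \eqref{tang}. The first observation is a packing argument, similar to Stone's lemma for nearest neighbours \cite{Sto}. We write $\|S(\omega)\|$ for the $C^1$ norm of $S(\omega,\cdot)$.

\begin{lemma}\label{lem:pack}
Let $Z$ and $Z'$ each have distinct positions, with responses $S_i$ and $S_i'$. Then
\[
\frac1N\sum_i\int_\Sp\|S_i(\omega)-S_i'(\omega)\|\,d\omega\le C\,d_N(Z,Z').
\]
The same holds for $\mb_{\{j(i,\omega)\in\mathcal J\}}S_i$, for any fixed set of labels $\mathcal J$.
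\end{lemma}
\begin{proof}
Fix $\omega$ outside the null set where ties occur. Suppose that two agents both see $j$ in direction $\omega$. Their transverse offsets $p,p'$ must satisfy $|p-p'|>\e$, since otherwise the one closer to $j$ would hide $j$ from the other. As the offsets lie in a ball of radius $\e$, each agent is seen by at most $3^{d-1}$ others.

Let $I=\{i:x_i\ne x_i'\}$. At most $(1+2\cdot3^{d-1})|I|$ agents belong to $I$ or see a member of $I$ in one of the two configurations. Every other agent sees nobody in both configurations, or sees the same agent $j$ at the same depth in both. In the last case $\|S_i-S_i'\|\le C\min(1,|v_j-v_j'|)$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:vis}
The rule \eqref{vision} satisfies {\bf(H1)} and {\bf(H2)}. For $\lambda<\infty$, the force is \eqref{force}. For $\lambda=\infty$ it is
\[
F[g](x,v)=\frac1{\rho_g(x)}\int_{\Sigma(v)}\int k(\omega,0,v,w)\,g(x,w)\,dw\,d\omega .
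\]
\end{proposition}
\begin{proof}
Assumption {\bf(H1)} follows from $|\Sigma(v)\Delta\Sigma(w)|\le C|v-w|$. By Lemma \ref{lem:pack}, the functional $\Phi^N=\frac1N\sum_i\varphi(z_i)\cdot A_i$ is $C$-Lipschitz for $d_N$. It is therefore enough to consider exact samples from $g^{\otimes N}$. For these, the Efron--Stein inequality bounds the variance of $\Phi^N$ by $C/N$, so only the mean has to be computed.

The map $g\mapsto F[g]g$ is continuous in $L^1$. For $\lambda<\infty$ this follows from \eqref{Sbd}. For $\lambda=\infty$ it follows from $\rho_g|F[g]-F[\tilde g]|\le C\int|g-\tilde g|\,dw$. In view of \eqref{tens}, we may thus assume that $g\in C(\T^d;L^1_v)$ and $\rho_g>0$.

Fix $x_1=x$ and $\omega$. Let $\mathcal C_r$ be the cylinder of radius $\e$ and length $r$ along the line of sight. On the event that an agent is seen, its depth and velocity have density
\begin{equation}\label{hit}
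(N-1)\Big(\int_{p\perp\omega,\ |p|\le\e}g(x+r\omega+p,w)\,dp\Big)\Big(1-\int_{\mathcal C_r}\rho_g\Big)^{N-2}.
\end{equation}
If $\lambda<\infty$, this converges in $L^1(dr\,dw)$ to $\lambda g(x+r\omega,w)e^{-\lambda\int_0^r\rho_g}$. If $\lambda=\infty$, an agent is seen with probability tending to one, its depth tends to zero, and the law of its velocity tends to $g(x,\cdot)/\rho_g(x)$. Integrating over $\omega$ and $z_1$ gives the result.
\end{proof}

\subsection{Voronoi neighbours}
Write $j\sim i$ if $j\neq i$ and the Voronoi cells of $x_i$ and $x_j$ in $\T^d$ touch. For a bounded Lipschitz function $k$, let
\[
A_i=\frac1{\#\{j:j\sim i\}}\sum_{j\sim i}k(v_i,v_j),
\]
with $A=0$ if two positions coincide. A typical agent now has a bounded number of neighbours.

\begin{proposition}
This rule satisfies {\bf(H1)} and {\bf(H2)}, with $F[g](x,v)=\rho_g(x)^{-1}\int k(v,w)g(x,w)\,dw$.
\end{proposition}
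\begin{proof}
Assumption {\bf(H1)} is clear. For {\bf(H2)} we use stabilization, as in \cite{PY}. Let $Z$ have law $g^{\otimes N}$ and put $r=N^{-1/d}$. Call $i$ \emph{good} if two conditions hold: the cell of $x_i$, computed from the points of $B(x_i,Kr)$, lies in the open ball $B(x_i,Kr/2)$; and $B(x_i,2Kr)$ contains at most $K'$ points. The neighbours of a good agent are determined by the points of $B(x_i,Kr)$.

Suppose that $x_1=x$ is a Lebesgue point of $x\mapsto g(x,\cdot)\in L^1_v$, with $\rho_g(x)>0$. The points $((x_j-x)/r,v_j)_{j\ge2}$ then converge, in total variation on bounded spatial sets, to a Poisson process of intensity $dy\otimes g(x,w)dw$. The limits around two distinct points are independent. In the limit, the cell of the origin is a.s.\ bounded. The velocities are independent of the positions and have law $g(x,\cdot)/\rho_g(x)$.

Given $\kappa>0$, choose $K$ and then $K'$ large. Computing first and second moments, we find that with probability tending to one at most $\kappa N$ agents are not good, and $\frac1N\sum_i\varphi(z_i)\cdot A_i$ is within $C\kappa$ of $\int\varphi\cdot F[g]g$.

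Now let $Z'$ have distinct positions, with $d_N(Z,Z')\le\delta^2<1$. The set $I=\{i:\mathsf d(z_i,z_i')>\delta\}$ has at most $\delta N$ elements, and the other positions are unchanged. Any point of $\T^d$ is within distance $Kr$ of at most $K'$ good agents. So all but $2K'\delta N$ good agents have no old or new position from $I$ in $B(x_i,Kr)$. For these agents, $|A_i(Z)-A_i(Z')|\le C\delta$. Let $N\to\infty$, then $\delta\to0$, then $\kappa\to0$.
\end{proof}

If $k(v,w)=w-v$ on a ball containing the initial velocities in its interior, then the velocities stay in that ball. Theorem \ref{thm:mf} then derives the strong local alignment force of \cite{KMT} from deterministic Voronoi dynamics.

\section{Propagation of chaos: Proof}

Let $f$ be given by Theorem \ref{thm:wp}. Fix $T$, and put $h_N(t)=N^{-1}\Hh(P_t^N|f_t^{\otimes N})$, which is bounded on $[0,T]$ uniformly in $N$. For an agent at position $x$ and a field $B(v)$, write
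\[
\mathcal DB=\dv_vB+B\cdot\nabla_v\log f_t(x,v).
\]
Combining \eqref{liou} with the chain rule for $\log f_t(Z_1(t))$ and with \eqref{logeq}, we get
\begin{equation}\label{ent1}
h_N(t)\le h_N(0)-\int_0^t\E\big[\mathcal D(A_1-F[f_s])(Z(s))\big]\,ds .
\end{equation}
For responses $S(\omega,v)$, property (a) and Jensen's inequality give
\begin{equation}\label{edge}
\int_\B\Big|\mathcal D\int_{\Sigma(v)}S\,d\omega\Big|^pdv\le C\int_\Sp\|S(\omega)\|^p\,d\omega,\qquad p=1,2 .
\end{equation}

\medskip\noindent{\bf Step 1. Separating observers from observed agents.} The edge term in $\dv_{v_1}A_1$ is not continuous in $v_1$, so Theorem \ref{thm:mf} cannot be applied to it directly. We first reduce it to an average over $v_1$. Let $n=\lceil N/2\rceil$ and, for $i\le n$, define
\[
\tilde S_i=\frac{N-1}{N-n}\,\mb_{\{j(i,\omega)>n\}}S_i,\qquad
u_i(v)=\mathcal D\int_{\Sigma(v)}\big(\tilde S_i(\omega,v)-S[f_t](x_i,\omega,v)\big)\,d\omega .
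\]
By exchangeability, each observed agent contributes equally to the expectation in \eqref{ent1}. That expectation therefore equals $\frac1n\sum_{i\le n}\E\,u_i(V_i)$.

The function $u_i$ is bounded. It is measurable with respect to the $\sigma$-field $\mathcal G$ generated by all the positions and by $V_{n+1},\dots,V_N$. Let $m_i=f_t(X_i,\cdot)/\rho_{f_t}(X_i)$. By \eqref{tang} we have $\int u_im_i\,dv=0$, and hence $\log\int e^{-u_i}m_i\,dv\le C\int_\B u_i^2\,dv$. The chain rule and superadditivity of relative entropy give
\[
\sum_{i\le n}\E\,\Hh(\Law(V_i|\mathcal G)\,|\,m_i)\le Nh_N .
\]
Apply the entropy inequality conditionally on $\mathcal G$. Then \eqref{ent1} becomes
\begin{equation}\label{ent2}
h_N(t)\le h_N(0)+\int_0^t\big(2h_N(s)+C\,\E\,\Xi_s^N(Z(s))\big)ds,\qquad\Xi_t^N=\frac1n\sum_{i\le n}\int_\B u_i^2\,dv .
\end{equation}
By \eqref{edge} and Lemma \ref{lem:pack}, $\Xi_t^N$ is bounded and $C$-Lipschitz for $d_N$ on configurations with distinct positions.

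\medskip\noindent{\bf Step 2. The static limit.} For every density $g$ on $\T^d\times\B$, we claim that
\begin{equation}\label{static}
\int\Xi_t^N\,dg^{\otimes N}\to\Xi_t[g]:=\int\rho_g(x)\int_\B\big|\mathcal D(F[g]-F[f_t])\big|^2\,dv\,dx .
\end{equation}
Both sides are Lipschitz in $g\in L^1$, uniformly in $N$, by \eqref{tens}, \eqref{Sbd} and \eqref{edge}. So we may assume that $g\in C(\T^d;L^1_v)$.

Fix $x_1$ and $v$. The label of the agent seen in a given direction is uniform, and is independent of its depth and velocity. By \eqref{hit}, the means of $\tilde S_1$ and $\nabla_v\tilde S_1$ thus converge to $S[g]$ and $\nabla_vS[g]$ for each $\omega$.

For $\omega\ne\omega'$, the two cylinders intersect in a volume $O(\e^d)=o(1/N)$. With probability tending to one, their intersection contains no other agent. By the Poisson approximation, the responses in the two directions are asymptotically independent. Now $u_1(v)$ is an integral of these responses against $d\omega$ and $\nu_v$. By (c), these measures have no atoms; this is the only place where the restriction on $d$ and $\theta$ is used. Dominated convergence shows that the variance of $u_1(v)$ tends to zero, which proves \eqref{static}.

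\medskip\noindent{\bf Step 3. Control by the relative entropy.} Write $|g-f_t|=q_1+q_2$, where $q_1$ is the part on $\{g\le2f_t\}$. The function $s\log s-s+1$ is at least $c(s-1)^2$ on $[0,2]$, and at least $c(s-1)$ on $[2,\infty)$. Since $f_t$ is bounded,
\[
\|q_1\|_{L^2}^2+\|q_2\|_{L^1}\le C\Hh(g|f_t),\qquad\rho_g\le C+\int q_2\,dv .
\]
Split the quantity $D$ of \eqref{Sbd} accordingly as $D_1+D_2$. We have $\min(1,D)^2\le2D_1^2+2D_2$. By \eqref{edge} and \eqref{Sbd},
\begin{equation}\label{quad}
\Xi_t[g]\le C\iint\rho_g\min(1,D)^2\,d\omega\,dx\le C\big(\|q_1\|_{L^2}^2+\|q_2\|_{L^1}\big)\le C\Hh(g|f_t).
\end{equation}

\medskip\noindent{\bf Step 4. Conclusion.} Take any subsequence along which $\mu^N$ converges in law to a curve $g$. Let $\bar h(t)=\limsup h_N(t)$ along it. Theorem \ref{thm:mf}(i), the Lipschitz bound on $\Xi^N_s$ and \eqref{static} give
\[
\int_0^t\E\,\Xi_s^N(Z(s))\,ds\to\int_0^t\E\,\Xi_s[g_s]\,ds .
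\]
By \eqref{quad} and \eqref{lsc}, $\E\,\Xi_s[g_s]\le C\bar h(s)$. Hence \eqref{ent2} and Fatou's lemma yield $\bar h(t)\le C\int_0^t\bar h(s)\,ds$, so that $\bar h=0$ on $[0,T]$. By tightness, $h_N(t)\to0$ along the full sequence. Convergence of the marginals follows from superadditivity and Pinsker's inequality. This proves Theorem \ref{thm:poc}.\qed

\end{document}
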